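\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bg}{{\bf g}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\uv}{\underline v}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Future stability of extremely tilted fluids with vacuum for the Einstein--Euler system with positive cosmological constant: Uniform estimates in the range $\frac13\le c_s^2<1$ and the null dust limit}
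\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Einstein--Euler system with a positive cosmological constant and equation of state $p=c_s^2\rho$. Fournodavlos, Marshall and Oliynyk proved that certain homogeneous solutions, whose velocity becomes null at infinity, are future stable for $\frac13<c_s^2<\frac37$, and later reached $c_s^2<\frac57$ for two fluids. These results require a positive density, and their top order estimates degenerate at a rate that is unbounded as $c_s\to1$. We prove a global existence and stability theorem without these restrictions. It applies to large data with nowhere vanishing tilt, posed at a late time on any closed oriented three-manifold. The density may vanish on an arbitrary closed set, so that fluid bodies surrounded by vacuum are included. The number of derivatives, the initial time and the global bounds are the same for all $c_s^2\in[\frac13,1)$. The theorem also covers null dust, and we show that the fluid solutions converge to Einstein--null dust solutions as $c_s\to1$, uniformly up to future infinity. The proof rests on a symmetric hyperbolic system for selected first derivatives of the fluid variables, which stays regular when the fluid reaches the speed of light, and on a modified energy that removes a loss of derivatives in the coupling to gravity.
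\end{abstract}

\tableofcontents

\section{Introduction}

A perfect fluid in a universe with cosmological constant $\Lambda>0$ obeys the Einstein--Euler system
\begin{align}
\label{EE}&{\bf Ric}-\tfrac12{\bf R}\,\bg+\Lambda\bg=T,\\
\label{Euler}&\dv_{\bg}T=0,\qquad T=(\rho+p)u\otimes u+p\,\bg,\qquad p=c_s^2\rho .
\end{align}
We rescale the metric so that $\Lambda=3$. Throughout, $\frac13\le c_s^2<1$, and we set
\begin{equation}\label{param}
\alpha=\frac{c_s^2}{1-c_s^2}\in[\tfrac12,\infty),\qquad A_s=2\alpha-1=\frac{3c_s^2-1}{1-c_s^2},\qquad \delta_s=\min\{A_s,\tfrac12\}.
\end{equation}

\subsection{The radiation threshold and extreme tilt}

For $c_s^2\le\frac13$, the FLRW solutions are future stable \cite{RS,Sp,HS,LK,Ol1}. Above this value, homogeneous models \cite{GE} and expansions at infinity \cite{LEUW,Ren} point to a different behavior, called extreme tilt. The Lorentz factor of the fluid grows like $e^{A_st}$ in cosmological time $t$, and its velocity approaches the light cone. At points where the asymptotic tilt vanishes, Rendall \cite{Ren} predicted that $\nabla\log\rho$ blows up; see \cite{BMO,Ol3,Mar}. The present paper is about nowhere vanishing tilt.

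\subsection{Previous stability results beyond radiation}

On a fixed exponentially expanding FLRW spacetime, homogeneous tilted fluids are stable for all $\frac13<c_s^2<1$, by work of Oliynyk \cite{Ol2} and Marshall--Oliynyk \cite{MO}. For the coupled system, Fournodavlos, Marshall and Oliynyk \cite[Theorem 1.1]{FMO1} proved the future stability of tilted homogeneous solutions on $\mathbb S^3$ for $\frac13<c_s^2<\frac37$, under perturbations that are small in $H^N$, $N\ge7$. In \cite{FMO2} they treated two-fluid Bianchi I solutions with $\frac13<c_s^2<\frac57$. To our knowledge, this is the largest range in the literature without symmetry. The full range is expected in \cite{FMO2}, where it is reported to hold in Gowdy symmetry by work of Marshall.

All of these theorems concern small perturbations of a homogeneous solution with positive density, at a fixed sound speed. The highest derivatives of the renormalized fluid variables are allowed to grow, at an exponential rate proportional to $A_s$.

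\subsection{Main results: Vacuum, null dust, and uniformity in the sound speed}

\subsubsection{The matter model}

For $\rho>0$, let $h=\rho^{c_s^2/(1+c_s^2)}$ and $\fm=\rho h^{-2}$, and consider the renormalized velocity $v=hu$ of \cite{FMO1} as a one-form. Then, with $\kappa=1$, the equations \eqref{Euler} become
\begin{gather}
\label{T}T=(1+c_s^2)\fm\,v\otimes v+c_s^2\fm h^2\bg,\qquad \bg^{-1}(v,v)=-h^2,\qquad h=\kappa\fm^\alpha,\\
\label{motion}dv(v^\sharp,\cdot)=0,\qquad \dv_{\bg}(\fm v)=0 .
\end{gather}
Indeed, \eqref{T} implies $\fm\,dh=\alpha h\,d\fm$ and ${\bf D}_{v^\sharp}v=dv(v^\sharp,\cdot)-h\,dh$, and therefore
\begin{equation}\label{divT}
\dv_{\bg}T=(1+c_s^2)\big\{\dv_{\bg}(\fm v)\,v+\fm\,dv(v^\sharp,\cdot)\big\}.
\end{equation}
We take \eqref{T}--\eqref{motion} as our matter model. Here $\kappa\ge0$ is a constant, $\fm,h\ge0$ are smooth functions, and $v$ is smooth, nowhere zero and future directed.
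\begin{itemize}
\item If $\kappa>0$, this is a perfect fluid with $\rho=\fm h^2$ and $u=v/h$ on $\{\fm>0\}$, and vacuum on $\{\fm=0\}$. On the latter set $v$ is null and geodesic.
\item If $\kappa=0$, this is null dust. The null congruence need not be hypersurface orthogonal, and $c_s$ enters only through the constant factor in $T$.
\end{itemize}
An initial data set on a manifold $\Sigma$ consists of smooth fields $(\mathring g,\mathring k,\mathring\uv,\mathring\fm,\mathring h)$ with $\mathring h=\kappa\mathring\fm^\alpha$, where $\uv$ denotes the spatial part of $v$. With ${\bf e}_0$ the future unit normal and $\mathring k=-\frac12\mathcal L_{{\bf e}_0}\bg$, they must satisfy
\begin{equation}\label{constraints}
\mathrm{Scal}(\mathring g)-|\mathring k|^2+(\tr\mathring k)^2=6+2T({\bf e}_0,{\bf e}_0),\qquad \dv\mathring k-d\tr\mathring k=-T({\bf e}_0,\cdot).
\end{equation}

\subsubsection{Brief framework}

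Let $\Sigma$ be a closed oriented three-manifold. We fix a global frame $Y_1,Y_2,Y_3$, and let $\bar g$ be the metric for which it is orthonormal. The spacetime is $(0,\tau_0]\times\Sigma$, with future infinity at $\tau=0$. One should think of $\tau$ as $e^{-t}$. Components refer to the frame $Y_0=\partial_0:=-\partial_\tau$, $Y_i$, and $\nabla$ is the Levi-Civita connection of $-d\tau^2+\bar g$. We define $g,m,\sigma,y$ by
\begin{equation}\label{resc}
\bg=\tau^{-2}g,\qquad \fm=\tau^2m,\qquad h=\tau\sigma,\qquad g^{0\mu}=-\delta_0^\mu+\tau y^\mu .
\end{equation}
Thus $g^{-1}(v,v)=-\sigma^2$ and $\sigma=\kappa\tau^{A_s}m^\alpha$. We use the conformal wave gauge of Oliynyk \cite{Ol1}, in the form
\begin{equation}\label{gauge}
\cG^\nu:=\Gamma^\nu-2y^\nu=0,\qquad \Gamma^\nu=-\nabla_\mu g^{\mu\nu}+\tfrac12g^{\mu\nu}\tr(g\nabla_\mu g^{-1}),\qquad y|_{\tau=\tau_0}=0 .
\end{equation}

\subsubsection{Main theorem}

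\begin{theorem}\label{thm}
Let $N\ge4$ be an integer and $R\ge1$. There are constants $\tau_*\in(0,1]$ and $C_*$, depending only on $N$, $R$ and $(\Sigma,Y_i)$, with the following property. Let $c_s^2\in[\frac13,1)$, $\kappa\ge0$ and $0<\tau_0\le\tau_*$. Consider an initial data set such that, with $\mathring m=\tau_0^{-2}\mathring\fm$ and $\mathring\sigma=\tau_0^{-1}\mathring h$,
\begin{gather}
\label{data1}\|\tau_0^2\mathring g\|_{H^{N+1}}+\|\tau_0(\mathring k+\mathring g)\|_{H^N}+\|\mathring\uv\|_{H^{N+1}}+\|\mathring m\|_{H^N}+\alpha^3\|\mathring\sigma\|_{H^{N+1}}\le R,\\
\label{data2}\tau_0^2\mathring g\ge R^{-1}\bar g,\qquad |\mathring\uv|_{\bar g}\ge R^{-1}.
\end{gather}
\begin{enumerate}
\item[(i)] \emph{Global existence.} There is a unique smooth solution of \eqref{EE}, \eqref{T}, \eqref{motion} on $(0,\tau_0]\times\Sigma$, in the gauge \eqref{gauge}, with these data at $\tau=\tau_0$. It is future causally geodesically complete, and for all $\tau\in(0,\tau_0]$,
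\begin{equation}\label{main.est}
\|(g^{-1},\partial g^{-1},y,v,m)\|_{H^N}\le C_*,\qquad \|\sigma\|_{H^N}\le C_*\alpha^{-2}(\tau/\tau_0)^{\delta_s},\qquad |\uv|_{\bar g}\ge(2R)^{-1}.
\end{equation}
\item[(ii)] \emph{Stability.} Let a second, primed, data set satisfy the same hypotheses with the same $c_s,\kappa,\tau_0$. Let $\mathring\varepsilon$ be the left side of \eqref{data1} for the difference of the two data sets. Then
\begin{equation}\label{stab.est}
\sup_{0<\tau\le\tau_0}\|(g^{-1}-g'^{-1},\,\partial g^{-1}-\partial g'^{-1},\,v-v',\,m-m')\|_{H^N}\le C'\mathring\varepsilon,
\end{equation}
where $C'$ depends only on $N,R,c_s,\tau_0$ and the primed data.
\item[(iii)] \emph{Extreme tilt.} Let $c_s^2>\frac13$. There are smooth limits $g^\infty,v^\infty,m^\infty$, and a constant $C$ depending on the solution, such that
\begin{equation}\label{asym}
\begin{gathered}
\|g+d\tau^2-g^\infty\|_{H^N}+\|\uv-\uv^\infty\|_{H^N}\le C\tau,\\
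\|(v-v^\infty,\ m-m^\infty,\ \tau^{-A_s}\sigma-\kappa(m^\infty)^\alpha)\|_{H^N}\le C(\tau+\tau^{2A_s}).
\end{gathered}
\end{equation}
Here $g^\infty$ is a Riemannian metric on $\Sigma$, and $v^\infty$ is nowhere zero and null for $-d\tau^2+g^\infty$. A diffeomorphism of $\Sigma$ maps $\{\mathring m>0\}$ onto $\{m^\infty>0\}$. In Gaussian coordinates near infinity, $\bg=-dt^2+g_t$ with $g_t=e^{2t}g^\infty+O(1)$.
\item[(iv)] \emph{The limit $c_s\to1$.} Consider a sequence of such data sets with the same $\tau_0$, along which $c_s\to1$ and $(\mathring g,\mathring k,\mathring\uv,\mathring m)$ converges in $L^2$ to a smooth limit. Then $(g,v,m)$ converges in $C([0,\tau_0];H^{N-1})$ to the Einstein--null dust solution, with $T=2\fm\,v\otimes v$, that has the limiting data.
\end{enumerate}
\end{theorem}

\begin{proof}
Existence, uniqueness and \eqref{main.est} are proved in Proposition \ref{prop:global}. Part (ii) follows from Proposition \ref{prop:diff}. Part (iii) and completeness are proved in Propositions \ref{prop:asym} and \ref{prop:gauss}, and part (iv) in Proposition \ref{prop:limit}.
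\end{proof}

\begin{corollary}\label{cor}
The tilted homogeneous solutions on $\mathbb S^3$ of \cite{FMO1} are future stable for every $c_s^2\in(\frac13,1)$. More precisely, consider smooth data on a homogeneous slice that are sufficiently close to the background, in $H^6$ for the metric and in $H^5$ for the second fundamental form and the fluid. Their development contains a late slice to which Theorem \ref{thm} applies with $N=4$. With the background as the primed solution, $\mathring\varepsilon$ tends to zero with the size of the perturbation.
\end{corollary}

\begin{proof}
These solutions are constructed for all $c_s^2\in(\frac13,1)$ in \cite[Section 2.2 and Appendix B]{FMO1}. With $\tau=e^{-t}$, their rescaled spatial metrics converge to a Riemannian metric. In an orthonormal frame, the second fundamental form is $-\delta+O(\tau^2)$. Moreover, $\uv$ and $m$ have nonzero limits. Hence \eqref{data1}--\eqref{data2} hold strictly, with one value of $R$, on all late slices. Fix such a slice with $\tau_0\le\tau_*$. Since the density is positive, classical Cauchy stability applies on the compact time interval that precedes it.
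\end{proof}

\begin{remark}[Vacuum]\label{rem:vac}
No lower bound on $\mathring m$ is assumed, and by Appendix \ref{app} the matter data can be prescribed freely. Let $f\ge0$ be a smooth function whose zero set is a given closed set, and take $\kappa=1$ and $\mathring m=e^{-1/f}$. All positive powers of $\mathring m$ are smooth, and $\|\mathring m^\alpha\|_{H^{N+1}}\le C^\alpha$. Hence
\[
\alpha^3\|\mathring\sigma\|_{H^{N+1}}\le C^{1/2}\alpha^3(C\tau_0^2)^{\alpha-\frac12},
\]
which is bounded uniformly in $\alpha\ge\frac12$ once $C\tau_0^2\le\frac12$. The same holds for any smooth $\mathring m>0$. Thus a single choice of $\mathring m,\mathring\uv,\tau_0$ works for all sound speeds. We obtain future complete spacetimes containing fluid bodies of any shape, whose boundary particles move at the speed of light. As in \cite{Mak,Ren2}, the data include $\uv$ in the vacuum region.
\end{remark}

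\begin{remark}[The original variables]
For $\kappa=1$, \eqref{asym} gives $\rho=\tau^{2(1+c_s^2)/(1-c_s^2)}\big((m^\infty)^{2\alpha+1}+o(1)\big)$. Where $m^\infty>0$, the Lorentz factor is comparable to $\tau^{-A_s}$. These are the rates found in \cite{FMO1}. In \eqref{main.est} and \eqref{stab.est}, $v$ and $m$ are controlled without growth at the same order as the connection. The price is one more derivative of $\mathring\uv$ and $\mathring\sigma$.
\end{remark}

\begin{remark}[Scope]
Parts (i)--(iii) hold for any finite number of fluids and null dusts that interact only through gravity; see Remark \ref{rem:multi}. We do not claim that the constants in (ii) and (iii) are uniform in $c_s$. We also make no claim about data whose tilt vanishes somewhere; FLRW shows that (iii) can then fail. The limit in (iv) is not a stiff fluid, which would have $\fm\equiv1$.
\end{remark}

\subsection{Previous work on vacuum and null dust}

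Smooth gases with vacuum were constructed locally in time by Makino \cite{Mak}, and in general relativity by Rendall \cite{Ren2}. Their symmetrizing variable is $\int_0^\rho\sqrt{p'}\,(\rho+p)^{-1}d\rho$ or its Newtonian analogue, and it diverges for a linear equation of state. Our $\sigma$ plays the role of Makino's variable, at the cost of an infinite Lorentz factor on the boundary. For the Einstein--null dust system, Luk and Rodnianski \cite{LR} proved local existence for two dusts adapted to a double null foliation. Solutions with more dusts serve as backgrounds in work on Burnett's conjecture \cite{HL,Tou}. We do not know of an earlier global result without symmetry for either of the two situations treated here.

\subsection{Method of proof: Commuting with a contracted frame}

The energy estimate for the Einstein equations requires $m\in H^N$. The acoustic energy controls $\sigma=\kappa\tau^{A_s}m^\alpha$ instead. Recovering $m$ from $\sigma$ costs a factor $\tau^{-A_s}$, and it is impossible at vacuum. We therefore estimate $m$ from the continuity equation. This requires $\dv v\in H^N$, one derivative more than the regularity of the metric seems to allow.

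Only some of the first derivatives of $v$ enter $\dv v$. They are taken along spatial vector fields $Z_I$ that describe the rest space of the fluid, and that are Lorentz contracted in the direction of motion. We show that $\nabla v(Z_I,Z_J)$ and $Z_I\sigma$ satisfy a symmetric hyperbolic system whose coefficients stay regular when $v$ becomes null. Its terms of size $A_s/\tau$ are diagonal and have a good sign. Evolving the derivatives of the velocity in the rest frame is an idea from Friedrich's formulation \cite{Fr}, which assumes a timelike flow.

The system is forced by second derivatives of the metric, which we do not control in $H^N$. The trace of the forcing is, by the Einstein equations, a derivative along the flow. This is the familiar gain in the Raychaudhuri equation, used for optical functions for instance in \cite{HL}. We remove this part by a correction to the energy, in the spirit of normal forms \cite{Sh}. A Codazzi identity turns the remainder into null forms \cite{Kl}, in which the derivatives can be exchanged. A second correction, based on the gauge condition, makes the estimate uniform as $c_s\to1$.

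\subsection{Outline of the paper}

Section \ref{sec:setup} derives the equations. Section \ref{sec:norms} introduces the energies and the bootstrap assumption. Section \ref{sec:est} contains the energy estimates and the proof of global existence. Section \ref{sec:asym} treats the asymptotics and the limit $c_s\to1$. Initial data are constructed in Appendix \ref{app}.

\subsection{Notation}

\begin{itemize}
\item The indices $\mu,\nu$ range over $0,\dots,3$, the indices $i,l$ over $1,2,3$, and the indices $I,I',J$ over $1,\dots,4$. Repeated indices are summed, except for the index on $\chi_I:=\delta_{I4}$.
\item $Y$ stands for any $Y_i$, $\partial$ for any $Y_\mu$, and $Y^\iota$ for a product of $|\iota|$ of the $Y_i$. All norms and integrals are taken on a slice $\{\tau\}\times\Sigma$, using $\bar g$ and spatial derivatives only.
\item We use the standard Moser estimates for products and compositions \cite{Tay}, and in particular
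\begin{equation}\label{Moser}
\|[Y^\iota,f]f'\|_{L^2}\le C\big(\|Yf\|_{C^0}\|f'\|_{H^{K-1}}+\|f\|_{H^K}\|f'\|_{C^0}\big),\qquad|\iota|\le K.
\end{equation}
\end{itemize}

\section{Setting up the problem}\label{sec:setup}

\subsection{The reduced equations}

From now on, indices are raised with $g$. Define
\begin{gather*}
n=(-g^{00})^{-1/2},\qquad X^\mu=g^{0\mu},\qquad e^\ell=v(X)>0,\\
w=e^{-\ell}v,\qquad L=w^\sharp,\qquad b=e^{-\ell}\sigma,\qquad\beta=b/n .
\end{gather*}
Then $L=\partial_0+L^iY_i$ and $g(L,L)=-b^2$, and $\beta\in[0,1]$ is the inverse Lorentz factor. Let
\begin{equation}\label{theta}
\theta=e^{-\ell}g^{\mu\nu}\nabla_\mu v_\nu-2w(y),\qquad \lambda=\frac{A_s}\tau+\alpha\theta .
\end{equation}
We have $e^\ell\theta=\dv_gv+v(\cG)$ and $\dv_\bg(\fm v)=\tau^4\dv_g(mv)$. So in the gauge \eqref{gauge}, the matter equations imply
\begin{equation}\label{redF}
g^{-1}(v,v)=-\sigma^2,\qquad dv(L,\cdot)=0,\qquad Lm=-\theta m,\qquad L\sigma=-\lambda\sigma .
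\end{equation}
The Einstein equations read ${\bf Ric}-3\bg=S$, where $S=\tau^2m\{(1+c_s^2)v\otimes v+\frac12(1-c_s^2)\sigma^2g\}$. Let $D$ be the connection of $g$, and let $\square=g^{\mu\nu}Y_\mu Y_\nu$ act on components. Recall that
\begin{gather*}
{\bf Ric}-3\bg=\mathrm{Ric}(g)+\tfrac2\tau D^2\tau+\tfrac1\tau(\tr_gD^2\tau-3y^0)g,\\
2\,\mathrm{Ric}(g)^{\mu\nu}=\square g^{\mu\nu}+2D^{(\mu}\Gamma^{\nu)}+Q^{\mu\nu},
\end{gather*}
where $Q$ is a smooth function of the point of $\Sigma$ and of $(g^{-1},\partial g^{-1})$. Since $(d\tau)^\sharp=-X=\partial_0-\tau y$,
\[
D^\mu D^\nu\tau=-\tfrac12\partial_0g^{\mu\nu}-\tau D^{(\mu}y^{\nu)}+X^{(\mu}y^{\nu)},\qquad \tr_gD^2\tau=\Gamma^0 .
\]
It follows that the equation
\begin{equation}\label{redG}
\square g^{\mu\nu}-\frac2\tau\partial_0g^{\mu\nu}+\frac2\tau\big(g^{0\mu}y^\nu+g^{0\nu}y^\mu-y^0g^{\mu\nu}\big)+Q^{\mu\nu}=2S^{\mu\nu}
\end{equation}
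is equivalent to
\begin{equation}\label{offshell}
({\bf Ric}-3\bg-S)_{\mu\nu}=D_{(\mu}\cG_{\nu)}+\tau^{-1}\cG^0g_{\mu\nu}.
\end{equation}
We call \eqref{redF}, \eqref{redG} the \emph{reduced system}. In it, $m\ge0$ and $\sigma\ge0$ are independent unknowns.

\begin{lemma}\label{lem:wave}
Let $\mathfrak g^{il}=-g^{00}g^{il}$. Let $(\psi,j)$ be one of the pairs $(\mathfrak g^{il},0)$, $(\tau y^\mu,1)$, $(\tau y^\mu,2)$, and put $\Pi=\partial_0\psi+j\psi/\tau$. Then
\begin{equation}\label{first.order}
\partial_0\Pi+\frac{2-j}\tau\Pi=2n^2g^{0i}Y_i\Pi+n^2g^{il}Y_iY_l\psi+\mathcal R,\qquad \partial_0Y_i\psi+\frac j\tau Y_i\psi=Y_i\Pi .
\end{equation}
Here $\mathcal R$ denotes a smooth function of the point and of $(g^{-1},\partial g^{-1},y,w,\ell,m,b)$. It is regular at $\tau=0$, uniformly in $c_s$.
\end{lemma}

\begin{proof}
The bracket in \eqref{redG} equals $g^{00}y^\nu$ when $\mu=0$. It equals $2\tau y^iy^l-y^0g^{il}$ when $(\mu,\nu)=(i,l)$. In the equation for the product $g^{00}g^{il}$, the two singular contributions of the bracket cancel. In all three cases, therefore,
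\[
\square\psi-\tfrac2\tau\partial_0\psi-\tfrac{j(3-j)}{\tau^2}\psi=\mathcal R .
\]
Multiply by $n^2=1+\tau n^2y^0$, and use $g^{0i}=\tau y^i$ and $\partial_0\Pi+\frac{2-j}\tau\Pi=\partial_0^2\psi+\frac2\tau\partial_0\psi+\frac{j(3-j)}{\tau^2}\psi$.
\end{proof}

\subsection{Initial data and propagation of the gauge}\label{ss:data}

At $\tau=\tau_0$ we set $g=-d\tau^2+\tau_0^2\mathring g$ and $\partial_0g_{il}=-2\tau_0(\mathring k+\mathring g)_{il}$. The condition $\cG=0$ then determines $\partial_0g^{0\mu}$.

Any smooth solution of the reduced system with these data solves the original equations. First, $\sigma=\kappa\tau^{A_s}m^\alpha$ follows by integrating \eqref{redF} along $L$. Next, $\dv_g(mv)=-m\,v(\cG)$, so that $\dv_\bg T$ is linear in $\cG$ by \eqref{divT}. The contracted Bianchi identity thus turns \eqref{offshell} into a linear homogeneous wave equation for $\cG$. Initially $\cG=0$, and \eqref{constraints} and \eqref{offshell} give $\partial_0\cG=0$ in the usual way. Hence $\cG\equiv0$.

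\subsection{The Euler equations in the contracted frame}

In this subsection we consider a smooth solution of the reduced system. We do not assume $\cG=0$.

Let $e_1,e_2,e_3$ be the $g$-orthonormal spatial frame obtained from the $Y_i$ by the Gram--Schmidt process. Let $e_0=-nX$ be the future unit normal, and put $e_4=0$. Write $L=n(e_0+V)$ with $V=V_Ie_I$, and put $V_4=\beta$, so that $V_IV_I=1$. Define
\begin{equation}\label{Z}
Z_I=e_I-V_IV,\qquad z_I=\beta V_I-\chi_I,\qquad W=n^{-1}V-\tfrac12n^{-2}L .
\end{equation}
The four fields $Z_I$ span the tangent space of the slice where $b>0$, and a plane where $b=0$. We have $V_IZ_I=0$ and $Z_I\otimes Z_I=e_I\otimes e_I-V\otimes V$. Direct computation gives
\begin{gather}
\label{ginv}g^{-1}=Z_I\otimes Z_I+L\otimes W+W\otimes L,\\
\label{alg}w(Z_I)=bz_I,\qquad z_IZ_I=-Z_4=\beta V,\qquad X=n^{-1}V-n^{-2}L .
\end{gather}
Every spatial vector satisfies $\xi=g(\xi,e_I)Z_I+n^{-1}w(\xi)V$. Consequently,
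\begin{equation}\label{span}
w(\xi)=b\zeta\quad\Longrightarrow\quad \xi=g(\xi,e_I)Z_I-\zeta Z_4 .
\end{equation}
In particular, each $bY_i$ is a combination of the $Z_I$ with smooth coefficients.

We introduce the tensors
\begin{gather*}
B_{\mu\nu}=e^{-\ell}\nabla_\mu v_\nu=\nabla_\mu w_\nu+w_\nu Y_\mu\ell,\qquad \pi=e^{-\ell}d\sigma=db+b\,d\ell,\\
F(\xi)=-\tfrac12(\nabla_\xi g^{-1})(w,w),\qquad P=F-b\pi,
\end{gather*}
and the scalars
\[
B_{IJ}=B(Z_I,Z_J),\qquad\pi_I=\pi(Z_I),\qquad s=\lambda b=-\pi(L),\qquad a=\alpha^{-1}+\beta^2 .
\]
The first two equations in \eqref{redF} imply
\begin{equation}\label{BP}
B(\cdot,L)=P=B(L,\cdot).
\end{equation}
\emph{We write $O_j$ for any polynomial of degree at most $j$ in
\[
B_{IJ},\quad\pi_I,\quad s,\quad\partial g^{-1},\quad y,
\]
whose coefficients are smooth functions of the point of $\Sigma$ and of $(g^{-1},w,b)$, and depend on $c_s$ at most polynomially through $\alpha^{-1}\in(0,2]$.} No negative powers of $b$ are allowed. A dot, as in $O_j\cdot(\dots)$, denotes a linear combination with coefficients $O_j$.

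\begin{lemma}\label{lem:first}
For $\xi\in\{L,Z_1,\dots,Z_4\}$ we have $\xi(O_0)=O_1$. Moreover,
\begin{gather}
\label{ell}L\ell=O_1,\qquad bZ_I\ell=-B_{I4}+bO_1,\\
\label{comm}L\big(v(Z_I)\big)=\sigma(\lambda\chi_I+O_1),\qquad [L,Z_I]=-\lambda\chi_IZ_4+O_1\cdot(Z_1,\dots,Z_4),\\
\label{theta.id}\theta=B_{JJ}+2\pi_4-\beta^2\lambda+2F(W)-2w(y)=O_1 .
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{span}, $b\pi(Y_i)=O_1$. Since $\pi(L)=-s$, all components of $P$ are $O_1$. Differentiating $e^\ell=v(X)$ gives $\xi\ell=B(\xi,X)+w(\nabla_\xi X)$. Together with \eqref{BP} and $bX=-Z_4-bn^{-2}L$, this proves \eqref{ell}.

It follows that $\xi b=\pi(\xi)-b\,\xi\ell$ and $\nabla_Lw=P-(L\ell)w$ are $O_1$. The values of $\nabla_{Z_I}w$ on $Z_J$, $L$ and $X$ are
\[
B_{IJ}-z_JbZ_I\ell,\qquad P(Z_I)+b^2Z_I\ell,\qquad -w(\nabla_{Z_I}X),
\]
and each is $O_1$. By \eqref{Z} and \eqref{alg}, every $Y_\mu$ is an $O_0$ combination of $Z_J,L,X$. Hence $\nabla_{Z_I}w=O_1$, and $\xi(O_0)=O_1$ by the chain rule.

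The first identity in \eqref{comm} follows from $v(Z_I)=\sigma z_I$ and $\lambda\beta=s/n$. From $dv(L,Z_I)=0$ and $v(L)=-\sigma b$ we then obtain
\[
w([L,Z_I])=e^{-\ell}\big\{L(v(Z_I))+Z_I(\sigma b)\big\}=b(\lambda\chi_I+O_1).
\]
The field $[L,Z_I]$ is spatial, and its components are $O_1$. So \eqref{span} gives the second identity.

Finally, \eqref{ginv} and \eqref{BP} give $\theta=B_{JJ}+2P(W)-2w(y)$, and $-2b\pi(W)=2\pi_4-\beta^2\lambda$.
\end{proof}

\begin{lemma}\label{lem:top}
The variables $B_{IJ},\pi_I$ satisfy
\begin{align}
\label{B.eq}LB_{IJ}+bZ_J\pi_I+\lambda(\chi_I+\chi_J)B_{IJ}&=-\tfrac12(\nabla^2_{Z_I,Z_J}g^{-1})(w,w)+O_2,\\
\label{pi0.eq}L\pi_I+\alpha bZ_I\theta+\lambda(1+\chi_I)\pi_I&=O_2,\\
\label{pi.eq}aL\pi_I+bZ_JB_{IJ}+2bZ_4\pi_I+\frac{A_s}{\alpha\tau}(1+\chi_I)\pi_I&=b(\nabla^2_{Z_I,W}g^{-1})(w,w)+O_2+\tau^{-1}O_0\cdot\partial g^{-1},
\end{align}
and the Codazzi identity
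\begin{equation}\label{Cod}
Z_JB_{IJ}-Z_IB_{JJ}=O_1\cdot(Yw,\,Yb,\,bY\ell)+O_2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $d\pi=-d\ell\wedge\pi$. Also $bZ_I\ell=O_1$, and $b\pi(\nabla_{Z_I}Z_J)=O_2$ by \eqref{span}. Hence
\begin{equation}\label{curl}
b(\nabla_{Z_I}\pi)(Z_J)=bZ_I\pi_J+O_2=bZ_J\pi_I+O_2 .
\end{equation}

\emph{Proof of \eqref{B.eq}.} Apply $L$ to $e^\ell B_{IJ}=(\nabla_{Z_I}v)(Z_J)$, commute the derivatives, and use $\nabla_Lv=e^\ell P$. The curvature of $\nabla$ contributes an $O_0$ term, so
\[
LB_{IJ}=(\nabla_{Z_I}P)(Z_J)+B([L,Z_I],Z_J)+\big\{(Z_I\ell)P(Z_J)+B(Z_I,\nabla_LZ_J)\big\}+O_2 .
\]
By \eqref{curl}, the first term is $-\frac12(\nabla^2_{Z_I,Z_J}g^{-1})(w,w)-bZ_J\pi_I+O_2$. By \eqref{comm}, the second is $-\lambda\chi_IB_{4J}+O_2$. The expression in braces equals
\[
(\nabla_{Z_I}w)(\nabla_LZ_J)+(Z_I\ell)\,e^{-\ell}L(v(Z_J))=O_2+(bZ_I\ell)(\lambda\chi_J+O_1)=-\lambda\chi_JB_{I4}+O_2,
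\]
where we used \eqref{comm}, \eqref{ell} and $\lambda b=s$.

\emph{Proof of \eqref{Cod}.} We have
\[
Z_{I'}B_{IJ}=e^{-\ell}(\nabla_{Z_{I'}}\nabla_{Z_I}v)(Z_J)-(Z_{I'}\ell)B_{IJ}+(Z_I\ell)\,w(\nabla_{Z_{I'}}Z_J)+O_2 .
\]
Differentiating $v(Z_J)=\sigma z_J$ gives $w(\nabla_{Z_{I'}}Z_J)=\pi_{I'}z_J+bZ_{I'}z_J-B_{I'J}$. Now antisymmetrize in $I,I'$. The sum $(Z_{I'}\ell)B_{IJ}+(Z_I\ell)B_{I'J}$ drops out, and we are left with
\[
Z_{I'}B_{IJ}-Z_IB_{I'J}=B([Z_{I'},Z_I],Z_J)+z_J(\pi_{I'}Z_I\ell-\pi_IZ_{I'}\ell)+O_2 .
\]
Contract $I'$ with $J$. The first term on the right has the required form, because $B(\xi,Z_J)=(\nabla_\xi w)(Z_J)+z_Jb\,\xi\ell$. By \eqref{alg}, the second becomes
\[
(\beta Z_I\ell)\,\big(V(b)+bV(\ell)\big)-n^{-1}\pi_I\,bV(\ell),
\]
which also has this form, since $\beta Z_I\ell=O_1$.

\emph{Proof of \eqref{pi0.eq} and \eqref{pi.eq}.} Equation \eqref{pi0.eq} follows by applying $Z_I$ to $L\sigma=-\lambda\sigma$ and using \eqref{comm}. Applying $Z_I$ to \eqref{theta.id}, with $Z_Iy^\mu=\tau^{-1}Z_Ig^{0\mu}$, gives
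\[
a\alpha Z_I\theta=Z_IB_{JJ}+2Z_I\pi_4-(\nabla^2_{Z_I,W}g^{-1})(w,w)+O_2+\tau^{-1}O_0\cdot\partial g^{-1}.
\]
Insert this into $a$ times \eqref{pi0.eq}, and note that $a\lambda=\frac{A_s}{\alpha\tau}+O_1$. By \eqref{Cod} and \eqref{span}, $bZ_IB_{JJ}=bZ_JB_{IJ}+O_2$. By \eqref{curl}, $bZ_I\pi_4=bZ_4\pi_I+O_2$. This gives \eqref{pi.eq}.
\end{proof}

\begin{lemma}\label{lem:hyp}
Where $\sigma>0$, the reduced system is equivalent to a symmetric hyperbolic system.
\end{lemma}

\begin{proof}
We take as unknowns $g^{-1}$, $\partial g^{-1}$, $v_i$, $\sigma$ and $m(\tau^{-A_s}\sigma)^{-1/\alpha}$, and determine $v_0$ from $g^{-1}(v,v)=-\sigma^2$. The last unknown is constant along $L$. Since $dv(L,L)=0$, the equation $dv(L,\cdot)=0$ is equivalent to its spatial part. By \eqref{BP} and the computation of \eqref{theta.id}, the equations for $v_i$ and $\sigma$ are equivalent to
\[
Z_J^iZ_J^l(Lv_l+bY_l\sigma)=\dots,\qquad aL\sigma+2bZ_4\sigma+bZ_J^iZ_J^lY_iv_l=\dots,
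\]
with right sides that contain no derivatives of the unknowns. The matrix $Z^i_JZ^l_J$ is positive definite for $b>0$. Equation \eqref{redG} is a system of wave equations.
\end{proof}

\section{Weights, total energy, and bootstrap assumption}\label{sec:norms}

\subsection{The weights}

Let
\[
\varpi=(\tau/\tau_0)^{\delta_s},\qquad \widehat b=\frac{\alpha^2b}\varpi,\qquad \omega=\frac{\delta_s\varpi}{\alpha\tau}+\frac1{\sqrt\tau},\qquad \Omega=\frac{\delta_s\varpi}\tau+\frac1{\sqrt\tau}.
\]
From \eqref{param} we have $\delta_s\le\alpha$, $A_s\le4\alpha\delta_s$ and $\alpha\le1+A_s-\delta_s$. For $\tau\le\tau_0\le1$, it follows that
\begin{gather}
\label{w1}1\le\tau^{-1}\le\omega^2,\qquad \omega\le\frac2\tau,\qquad 0\le\partial_0\omega\le\frac\omega\tau,\qquad \frac{A_s\varpi}{\alpha^2\tau}\le4\omega,\\
\label{w2}\omega\le2\Omega,\qquad \alpha\omega\le\Omega+\sqrt{\tau_0}\,\frac{A_s-\delta_s}\tau,\qquad \int_0^{\tau_0}\Omega\,d\tau\le3 .
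\end{gather}

\subsection{The energies}

Fix an integer $K\ge4$. From now on, $B$ and $\pi$ inside norms denote the collections $(B_{IJ})$ and $(\pi_I)$. Summing over the pairs of Lemma \ref{lem:wave}, we define
\begin{align*}
\cE_{geom}&=\|\mathfrak g\|_{L^2}^2+\sum_{(\psi,j)}\sum_{|\iota|\le K}\int(Y^\iota\Pi)^2+n^2g^{il}\,Y^\iota Y_i\psi\;Y^\iota Y_l\psi,\\
\cX^2&=1+\cE_{geom}+\|(w,\ell,m,\widehat b)\|^2_{H^K},\\
\cT&=\sum_{|\iota|\le K}\int|Y^\iota B|^2+a|Y^\iota\pi|^2 .
\end{align*}
The total energy, and the norm in which we measure errors, are
\[
\cE_K=\cX^2+\omega^{-2}\cT,\qquad \cD=\|B\|_{H^K}+\|\pi\|_{H^K}+\omega\cX .
\]
Note that $\tau^{-1}\cX\le\omega\cD$ by \eqref{w1}. The damped part of $\cT$ is
\[
\cN=\sum_{I,J}(\chi_I+\chi_J)\|B_{IJ}\|_{H^K}^2+\alpha^{-1}\|\pi\|_{H^K}^2\le2\cT .
\]
Under \eqref{data1}--\eqref{data2}, $\cE_N(\tau_0)$ is bounded in terms of $N$ and $R$.

\subsection{The bootstrap assumption}

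We consider smooth solutions of the reduced system, on a subinterval of $(0,\tau_0]$, that satisfy
\begin{equation}\label{Boot}
\|(g,g^{-1},\partial g^{-1},y,w,\ell,m,\widehat b)\|_{C^2}+\alpha\|\widehat b\|_{C^0}\le M .
\end{equation}
The constant $M$ will be chosen in terms of $R$. We always take $\tau_0$ small in terms of $M$. Then $g^{0\mu}$ is close to $-\delta^\mu_0$, and $g^{il}$ is uniformly positive definite.

\emph{The implicit constants in $\lesssim$ depend only on $M$ and $K$. In particular, they do not depend on $c_s$ or $\tau_0$.} The difference of the variables $\Pi$ for $j=2$ and $j=1$ is $y$, so $\|(g^{-1},\partial g^{-1},y)\|_{H^K}\lesssim\cX$.

\section{Future stability estimates}\label{sec:est}

\subsection{Basic estimates and identities}

For a fixed $|\iota|\le K$ we write $\dot f=Y^\iota f$, and $\dot g$ for the collection $Y^\iota g^{\mu\nu}$.

\begin{lemma}\label{lem:basic}
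Assume \eqref{Boot}. Then $\|B\|_{C^1}\lesssim1$, $\|O_0\|_{H^K}\lesssim\cX$, and
\begin{gather}
\label{b1}\|(B_{I4},B_{4I},\pi_I)\|_{C^1}\lesssim\varpi\alpha^{-2},\qquad\|(B_{I4},B_{4I},\pi_I)\|_{H^{K-1}}\lesssim\varpi\alpha^{-2}\cX,\\
\label{b2}\|O_j\|_{C^1}\lesssim\omega^j,\qquad\|O_j\|_{H^K}\lesssim\omega^{j-1}\cD\quad(j=1,2),\qquad\varpi\alpha^{-2}|\lambda|\lesssim\omega,\\
\label{b3}|LB_{IJ}|+|L\pi_I|\lesssim\omega^2,\qquad|Ls|\lesssim\omega^3,\qquad\|L\pi_I\|_{H^{K-1}}+\|\square\dot g\|_{L^2}\lesssim\omega\cD .
\end{gather}
If $\phi$ is one of $\dot w_\mu$, $\dot b$, $b\dot w_\mu$, $b\dot\ell$, then
\begin{equation}\label{b4}
\|\phi\|_{L^2}\lesssim\cX,\qquad\|Z_I\phi\|_{L^2}+\|L\phi\|_{L^2}\lesssim\cD .
\end{equation}
\end{lemma}

\begin{proof}
We have $B_{IJ}=O_0\cdot(1,Yw,Y\ell)$, with an additional factor $b$ for each index equal to $4$. Also $\pi_I=O_0\cdot(Yb,bY\ell)$. This gives the bound for $B$ and \eqref{b1}. Next, write \eqref{theta.id} as
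\begin{equation}\label{theta2}
(1+\alpha\beta^2)\theta=B_{JJ}+2\pi_4-A_s\tau^{-1}\beta^2+2F(W)-2w(y).
\end{equation}
By \eqref{w1}, $A_s\tau^{-1}b$ is $\widehat b$ times a function of $\tau$ bounded by $4\omega$. Likewise, $\alpha b$ is $\widehat b$ times a function of $\tau$ bounded by $2$. Hence $\theta$, and then $s=A_s\tau^{-1}b+\alpha b\theta$, are $\lesssim\omega$ in $C^1$ and $\lesssim\cD$ in $H^K$. This proves \eqref{b2}.

The bounds for $LB$ and $L\pi$ follow from \eqref{B.eq}, \eqref{pi0.eq}, \eqref{b1} and \eqref{b2}. Multiply \eqref{redG} by $n^2$, so that the coefficient of $\partial_0^2$ is constant, and commute with $Y^\iota$. This gives $\|\square\dot g\|_{L^2}\lesssim\tau^{-1}\cX$. The same equation, and $\tau\partial_0y^\mu=\partial_0g^{0\mu}+y^\mu$, give $|\partial^2g^{-1}|+|\partial y|\lesssim\tau^{-1}$. Applying $L$ to \eqref{theta2} now yields $|L\theta|\lesssim\omega^3$. We have
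\[
Ls=A_s\tau^{-2}b+\alpha bL\theta-\lambda^2b-sL\ell .
\]
Since $b\lesssim\varpi\alpha^{-3}$ by \eqref{Boot}, each term is $\lesssim\omega^3$.

For \eqref{b4}, apply $Y^\iota$ to the identities $\xi w=O_1$, $\xi b=O_1$ and $b\,\xi\ell=O_1$, where $\xi\in\{L,Z_I\}$. The commutators are $\lesssim\cX$ in $L^2$ by \eqref{Moser}. Moving the factor $b$ past $\xi$ costs $|\xi b|\lesssim\omega$.
\end{proof}

The following lemma exchanges two derivatives in a null form.

\begin{lemma}\label{lem:null}
Let $\phi$ be as in \eqref{b4}, and let $\|f\|_{C^1}\lesssim\omega$. Then
\begin{equation}\label{null1}
\Big|\int f\,Y_i\phi\;Z_I\dot g\Big|\lesssim\omega\cD^2 .
\end{equation}
If in addition $|Lf|\lesssim\omega^3$, then
\begin{equation}\label{null2}
\Big|\int f\,Y_i\phi\;L\dot g+\partial_0\int f\phi\,Y_i\dot g\Big|\lesssim\omega\cD^2 .
\end{equation}
\end{lemma}

\begin{proof}
For any vector field $\xi$,
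\[
f\,Y_i\phi\;\xi\dot g=f\,\xi\phi\;Y_i\dot g+Y_i(f\phi\,\xi\dot g)-\xi(f\phi\,Y_i\dot g)-\phi\big\{Y_if\;\xi\dot g-\xi f\;Y_i\dot g+f[Y_i,\xi]\dot g\big\}.
\]
Take $\xi=Z_I$ or $\xi=L$ and integrate. The spatial parts of these fields are bounded in $C^1$. Now use \eqref{b4}, $\|\partial\dot g\|_{L^2}\lesssim\cX$ and $\omega^3\cX^2\le\omega\cD^2$.
\end{proof}

\subsection{Energy estimates for the metric and the undifferentiated fluid variables}

\begin{proposition}\label{prop:low}
Assume \eqref{Boot}. Then $\partial_0\cE_{geom}\lesssim\cX^2$, and
\begin{equation}\label{low.est}
\partial_0\cX^2+\frac{2(A_s-\delta_s)}\tau\|\widehat b\|^2_{H^K}\lesssim\cX\cD+\alpha\omega\|\widehat b\|_{H^K}^2 .
\end{equation}
\end{proposition}

\begin{proof}
The system \eqref{first.order} is symmetric hyperbolic, with symmetrizer $\mathrm{diag}(1,n^2g^{il})$. Its singular coefficients $(2-j)/\tau$ and $j/\tau$ are nonnegative scalars that commute with $Y^\iota$, so their contributions can be dropped. All other terms are $\lesssim\cX^2$ by the Moser estimates.

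By \eqref{redF} and Lemma \ref{lem:first},
\begin{equation}\label{transport}
Lw_\mu=O_1,\qquad L\ell=O_1,\qquad Lm=-\theta m,\qquad L\widehat b+\frac{A_s-\delta_s}\tau\widehat b=-(\alpha\theta+L\ell)\widehat b .
\end{equation}
By \eqref{b2}, the first three right sides are $\lesssim\cD$ in $H^K$. The last is $\lesssim\alpha\omega\|\widehat b\|_{H^K}+\alpha\|\widehat b\|_{C^0}\cD$, and $\alpha\|\widehat b\|_{C^0}\le M$. The commutators with $L$ are $\lesssim\cX$ in $L^2$.
\end{proof}

\subsection{The top order estimate for the fluid}

\begin{proposition}\label{prop:top}
Assume \eqref{Boot} and $\cG=0$. There is a function $\cC(\tau)$, with $|\cC|\lesssim\cX\|B\|_{H^K}+\omega\cX^2$, such that
\begin{equation}\label{top.est}
\partial_0(\cT+\cC)+\frac{2A_s}\tau\cN\lesssim\omega\cD^2+\alpha\omega\cN .
\end{equation}
Without the assumption $\cG=0$, the same holds with $\alpha\omega\cD^2$ in place of $\omega\cD^2$.
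\end{proposition}

\begin{proof}
\emph{Step 1. The commuted equations.} Define
\[
\mathsf H_I=-\tfrac12w_\mu w_\nu Z_I\dot g^{\mu\nu},\qquad G=-w_\mu w_\nu W\dot g^{\mu\nu}.
\]
Both are $\lesssim\cX$ in $L^2$. We write $\approx$ for equality up to a term that is $\lesssim\omega\cD$ in $L^2$. We claim that
\begin{align}
\label{c1}L\dot B_{IJ}+bZ_J\dot\pi_I+\lambda(\chi_I+\chi_J)\dot B_{IJ}&\approx Z_J\mathsf H_I,\\
\label{c2}aL\dot\pi_I+bZ_J(\dot B_{IJ}+G\delta_{IJ})+2bZ_4\dot\pi_I+\frac{A_s}{\alpha\tau}(1+\chi_I)\dot\pi_I&\approx0,\\
\label{c3}LG&\approx-Z_I\mathsf H_I,\\
\label{c4}Z_J\dot B_{IJ}-Z_I\dot B_{JJ}&\approx O_1\cdot\big(Y\dot w,\,Y\dot b,\,Y(b\dot\ell)\big).
\end{align}
For \eqref{c1}, \eqref{c2} and \eqref{c4}, apply $Y^\iota$ to \eqref{B.eq}, \eqref{pi.eq} and \eqref{Cod}. The terms $O_2$ and $\tau^{-1}O_0\cdot\partial g^{-1}$ are negligible by \eqref{b2} and \eqref{w1}. By \eqref{Moser}, so are the commutators with $L$ and with the spatial operators. This includes the forcing terms, because their second derivatives of the metric have the form $Y\partial g^{-1}$.

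Two commutators remain. The factor $\lambda$ multiplies only components $B_{IJ}$ with an index $4$. For these, \eqref{b1} and \eqref{b2} give
\[
\|[Y^\iota,\lambda]B_{IJ}\|_{L^2}\lesssim\alpha\big(\|\theta\|_{C^1}\|B_{IJ}\|_{H^{K-1}}+\|\theta\|_{H^K}\|B_{IJ}\|_{C^0}\big)\lesssim\cD .
\]
Also, $\|[Y^\iota,a]L\pi_I\|_{L^2}\lesssim\omega\cD+\omega^2\cX\lesssim\omega\cD$ by \eqref{b3}.

Finally, \eqref{ginv} and Lemma \ref{lem:first} give $LG+Z_I\mathsf H_I\approx-\frac12w_\mu w_\nu\square\dot g^{\mu\nu}$. So \eqref{c3} follows from \eqref{b3}.

\emph{Step 2. The modified energy.} Multiply \eqref{c1} by $\dot B_{IJ}+G\delta_{IJ}$, \eqref{c2} by $\dot\pi_I$, and \eqref{c3} by $\dot B_{JJ}+G$, and add the results. Up to terms that are $\lesssim\omega\cD^2$ in $L^1$, we find
\begin{multline}\label{en.id}
\tfrac12L\big(|\dot B|^2+a|\dot\pi|^2+2G\dot B_{JJ}+G^2\big)+bZ_J\big((\dot B_{IJ}+G\delta_{IJ})\dot\pi_I\big)+bZ_4|\dot\pi|^2\\
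+\lambda\sum_{I,J}(\chi_I+\chi_J)\dot B_{IJ}^2+\frac{A_s}{\alpha\tau}\sum_I(1+\chi_I)\dot\pi_I^2
=\big\{\dot B_{IJ}Z_J\mathsf H_I-\dot B_{JJ}Z_I\mathsf H_I\big\}-2\lambda\dot B_{44}G .
\end{multline}
Here we used $|La|\lesssim\omega$. We integrate over $\Sigma$ and sum over $\iota$. The spatial derivatives on the left contribute $\lesssim\cD^2$. The integrals of $2G\dot B_{JJ}+G^2$ go into $\cC$. Since $|\lambda-A_s/\tau|\lesssim\alpha\omega$, the last two terms on the left account for the terms with $\cN$ in \eqref{top.est}.

After an integration by parts, the integral of the expression in braces is
\[
-\int(Z_J\dot B_{IJ}-Z_I\dot B_{JJ})\mathsf H_I+O(\cD\cX).
\]
By \eqref{c4} and \eqref{null1}, this is $\lesssim\omega\cD^2$ in absolute value.

It remains to treat $\int\lambda\dot B_{44}G$. Since $|\lambda|\lesssim\alpha/\tau$, its absolute value is $\lesssim\alpha\tau^{-1}\cD\cX\le\alpha\omega\cD^2$. This proves the last assertion of the proposition. For \eqref{top.est} we must remove the factor $\alpha$.

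\emph{Step 3. The last term when $\cG=0$.} We have $B_{44}=b^2O_0\cdot(1,Yw,Y\ell)$. By \eqref{Moser} and \eqref{b2}, up to an error $\lesssim\omega\cX$ in $L^2$, $\lambda\dot B_{44}$ is a sum of terms
\begin{equation}\label{B44}
f\,bY_i\zeta,\qquad f=sO_0,\qquad\zeta\in\{\dot w_\mu,\dot\ell\}.
\end{equation}
By \eqref{b2} and \eqref{b3}, every coefficient of the form $f=sO_0$ satisfies $\|f\|_{C^1}\lesssim\omega$ and $|Lf|\lesssim\omega^3$.

Expanding the divergence in $w(\cG)=0$ by means of \eqref{ginv}, we obtain
\[
(\nabla_Wg^{-1})(w,w)=-(\nabla_{Z_I}g^{-1})(Z_I^\flat,w)-(\nabla_Lg^{-1})(W^\flat,w)+\tfrac12\tr(g\nabla_Lg^{-1})-2w(y).
\]
We claim that applying $Y^\iota$ gives
\begin{equation}\label{G.dec}
G=O_0\cdot(Z\dot g,L\dot g)+r,\qquad\|r\|_{L^2}\lesssim\cX,\qquad\|Z_Ir\|_{L^2}\lesssim\cD+\tau^{-1}\cX .
\end{equation}
Indeed, $r$ consists of $Y^\iota(O_0\cdot(1,y))$ and of products $Y^{\iota_1}(O_0)\,Y^{\iota_2}\partial g^{-1}$ with $|\iota_1|+|\iota_2|\le K$ and $|\iota_2|\le K-1$. All terms of $Z_Ir$ are therefore $\lesssim\cX$ by the Moser estimates, except those containing $Z_IY^\iota(O_0)$ or $Z_I\dot y$. The former are $\lesssim\cD$, because $Z_I(O_0)=O_1$. The latter are $\lesssim\tau^{-1}\cX$, because $Yy^\mu=\tau^{-1}Yg^{0\mu}$.

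We now pair \eqref{B44} with \eqref{G.dec}. In $\int f\,bY_i\zeta\;r$, we write $bY_i$ as a combination of the $Z_I$ and integrate by parts. The result is $\lesssim\omega\cX(\cD+\tau^{-1}\cX)\lesssim\omega\cD^2$. In the other terms we replace $bY_i\zeta$ by $Y_i(b\zeta)$, at a cost $\lesssim\omega\cX^2$, and apply Lemma \ref{lem:null} with $\phi=b\zeta$. The integrals under $\partial_0$ in \eqref{null2} are $\lesssim\omega\cX^2$, and we include them in $\cC$.
\end{proof}

\subsection{The total energy and the difference of two solutions}

\begin{proposition}\label{prop:tot}
Let a smooth solution of the reduced system satisfy \eqref{Boot} on $[\tau,\tau_1]\subset(0,\tau_0]$, and let $K\ge4$.
\begin{enumerate}
\item[(a)] We have $\cE_K(\tau)\le C\cE_K(\tau_1)$, where $C$ depends only on $M$, $K$ and $c_s$.
\item[(b)] If $\cG=0$ and $\tau_0$ is small in terms of $M$ and $K$, then $C$ is independent of $c_s$.
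\end{enumerate}
\end{proposition}

\begin{proof}
We have $\omega^{-2}|\cC|\lesssim\omega^{-1}(\cX\cdot\omega^{-1}\|B\|_{H^K}+\cX^2)$. So for a large constant $C_1=C_1(M,K)\ge1$, the quantity
\[
\widetilde\cE=C_1\cX^2+\omega^{-2}(\cT+\cC)
\]
is comparable to $\cE_K$. By \eqref{w1}, $\cT\,\partial_0\omega^{-2}\le0$ and $|\cC\,\partial_0\omega^{-2}|\lesssim(\tau\omega)^{-1}\cE_K\le\omega\cE_K$. Put $\mathcal Q=\|\widehat b\|^2_{H^K}+\omega^{-2}\cN\le2\cE_K$. Then
\[
\cX\cD\le\omega^{-1}\cD^2\lesssim\omega\cE_K+\alpha\omega\mathcal Q .
\]
Propositions \ref{prop:low} and \ref{prop:top} now give
\[
\partial_0\widetilde\cE+\frac{2(A_s-\delta_s)}\tau\mathcal Q\le C_0\big(\omega\cE_K+\alpha\omega\mathcal Q\big),
\]
where $C_0$ is independent of $c_s$ if $\cG=0$. For (a), we bound the right side by $C(\alpha)\Omega\cE_K$. For (b), we take $C_0\sqrt{\tau_0}\le2$ and use the second inequality in \eqref{w2}. The part containing $(A_s-\delta_s)/\tau$ is absorbed on the left, leaving $\partial_0\widetilde\cE\lesssim\Omega\widetilde\cE$. In both cases Gr\"onwall's inequality applies, since $\int\Omega\,d\tau\le3$.
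\end{proof}

Given two solutions, we define $\cE_K^\Delta$, $\cX^\Delta$ and $\cD^\Delta$ by replacing each unknown with the difference of its two values and omitting the constant $1$. The coefficients $n^2g^{il}$ and $a$ are those of the unprimed solution.

\begin{proposition}\label{prop:diff}
Let two smooth solutions of the reduced system, with the same $c_s$, satisfy \eqref{Boot} on $[\tau,\tau_1]$. For $K\in\{0,N\}$,
\[
\cE_K^\Delta(\tau)\le C'\cE_K^\Delta(\tau_1).
\]
For $K=0$, $C'$ depends only on $M$ and $c_s$. For $K=N$, it depends also on $N$ and on bounds for $\cE_N(\tau_1)$ and $\cE'_{N+4}(\tau_1)$.
\end{proposition}

\begin{proof}
We subtract the two copies of \eqref{redG}, \eqref{first.order}, \eqref{transport} and the identities of Lemmas \ref{lem:first} and \ref{lem:top}. Each principal or damping term is split as
\[
\mathsf AU-\mathsf A'U'=\mathsf A(U-U')+(\mathsf A-\mathsf A')U',
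\]
where $\mathsf A$ is the operator acting on the unknown $U$. Constants may now depend on $\alpha$.

For $K=N$, Proposition \ref{prop:tot}(a) shows that the primed variables in \eqref{Boot} are bounded in $C^{N+2}$. So the pointwise bounds in \eqref{b1}, \eqref{b2}, and the one for $L\pi$, hold for the primed solution with $N$ more spatial derivatives. It also shows that the unprimed coefficients satisfy $\|O_0\|_{H^N}\le C'$ and $\|O_1\|_{H^N}\le C'\omega$. Commutators with a coefficient $f$ are then estimated by $\|[Y^\iota,f]f'\|_{L^2}\le C\|f\|_{H^N}\|f'\|_{H^{N-1}}$. For $K=0$ there are no commutators, and the pointwise bounds of Lemma \ref{lem:basic} suffice.

In both cases \eqref{theta2} gives $\|(\theta-\theta',s-s')\|_{H^K}\le C'\cD^\Delta$. Consequently,
\[
\|O_0-O_0'\|_{H^K}\le C'\cX^\Delta,\qquad\|O_j-O_j'\|_{H^K}\le C'\omega^{j-1}\cD^\Delta\quad(j=1,2).
\]
The new terms $(\mathsf A-\mathsf A')U'$ are of three kinds.
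\begin{itemize}
\item Differences of spatial operators, among them $L-L'$, contribute at most $C'\cD^\Delta$ in $H^K$.
\item So does $\lambda-\lambda'=\alpha(\theta-\theta')$, which multiplies bounded quantities.
\item The terms $(a-a')L'\pi'_I$ and $(\square-\square')g'^{-1}$ contain time derivatives. They are bounded by $C'\omega^2\cX^\Delta\le C'\omega\cD^\Delta$, and they occur only in \eqref{c2} and \eqref{c3}.
\end{itemize}
Hence \eqref{b4}, \eqref{low.est} and \eqref{c1}--\eqref{c4} hold with $\dot f=Y^\iota(f-f')$, with the unprimed coefficients, and with $\cX^\Delta,\cD^\Delta$ in place of $\cX,\cD$. Step 2 of Proposition \ref{prop:top} and the proof of Proposition \ref{prop:tot}(a) use only these relations.
\end{proof}

\subsection{Global existence in all of \texorpdfstring{$(0,\tau_0]\times\Sigma$}{spacetime}}

\begin{proposition}\label{prop:global}
Under the hypotheses of Theorem \ref{thm}, with $\tau_*$ small in terms of $N$ and $R$, the reduced system has a unique smooth solution on $(0,\tau_0]\times\Sigma$ with the data of Section \ref{ss:data}. It satisfies \eqref{Boot} with $M=M(R)$, as well as \eqref{main.est}. Every $\cE_K$ is bounded on $(0,\tau_0]$.
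\end{proposition}

\begin{proof}
\emph{Step 1. Local existence when $\sigma$ may vanish.} Consider smooth data for the reduced system at a time $\tau_1\in(0,\tau_0]$ that satisfy \eqref{Boot} strictly. Replace $\sigma$ by $\sigma+\epsilon$, keeping $g,\partial_0g,\uv,m$ fixed. For small $\epsilon>0$, \eqref{Boot} still holds with a uniform margin. By Lemma \ref{lem:hyp} and the theory of symmetric hyperbolic systems \cite{Tay}, there is a smooth local solution.

As long as \eqref{Boot} holds, Proposition \ref{prop:tot}(a) bounds all Sobolev norms, uniformly in $\epsilon$. For $\tau\ge\tau_1/2$, the equation $L\sigma=-\lambda\sigma$ keeps $\sigma$ bounded away from zero, so the solution can be continued. The equations also bound all time derivatives, uniformly in $\epsilon$. Hence \eqref{Boot} persists on an interval that does not depend on $\epsilon$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a smooth solution with the given data. It is unique by Proposition \ref{prop:diff} with $K=0$.

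\emph{Step 2. Improving the bootstrap assumption.} Suppose that the solution with the data of Section \ref{ss:data} satisfies \eqref{Boot} on $[\tau,\tau_0]$. We write $C_R$ for constants that depend only on $R$, and $C_M$ for constants that depend on $M,N,R$. Neither depends on $c_s$. We show that the left side of \eqref{Boot} is at most $C_R$ if $\tau_0$ is small in terms of $M,N,R$.

Since $\cG=0$, Proposition \ref{prop:tot}(b) gives $\cE_N\le C_M$. Proposition \ref{prop:low} with $K=4$ then gives $\cE_{geom}\le C_R+C_M\tau_0$. The components of $g^{-1}$ change by at most $M\tau_0$, so $\cE_{geom}$ is coercive with a constant that depends only on $R$. Hence $\|(g,g^{-1},\partial g^{-1},y)\|_{C^2}\le C_R$.

For the fluid we use three combinations whose equations contain no harmful singular term. The spatial components of $\nabla_Lv=e^\ell P$ are bounded by $C_M$. So is
\[
\theta-L\ell=g^{\mu\nu}\nabla_\mu w_\nu-2w(y),
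\]
because $g^{0\nu}\partial_0w_\nu=-w_\nu\partial_0g^{0\nu}$. It follows that $\uv$ and $me^\ell$ differ from their initial values by at most $C_M\tau_0$ in $C^0$. In particular, $|\uv|_{\bar g}\ge(2R)^{-1}$.

Let $q$ be the norm of $\uv$ in the metric induced by $g$, so that $n^2e^{2\ell}=q^2+\sigma^2$. The third combination is
\[
\Psi=\frac{\alpha^2\sigma}\varpi\Big(1+\frac{\sigma^2}{q^2}\Big)^{\alpha/2}.
\]
It satisfies
\[
L\Psi+\frac{A_s-\delta_s}\tau\Psi=-\alpha\tilde\theta\,\Psi,\qquad\tilde\theta=\theta-L\ell+L\log(q/n),\qquad|\tilde\theta|\le C_M .
\]
Since $\alpha\le1+A_s-\delta_s$, we have $L\Psi\le C_M\Psi$ for small $\tau_0$. Thus $\alpha\Psi\le2\sup\alpha\Psi(\tau_0)\le C_R$, by \eqref{data1}. The right side of the equation for $\Psi$ is therefore bounded by $C_M$. Integrating along $L$ gives
\[
|\Psi-(\tau/\tau_0)^{A_s-\delta_s}\Psi(\tau_0,\cdot)|\le C_M\tau_0 .
\]
The functions $z\mapsto(1+z^2/\alpha^2)^{\alpha/2}$ are smooth on compact sets, uniformly in $\alpha\ge\frac12$. So the three differences just estimated are bounded by $C_M$ in $H^4$. By the interpolation inequality $\|f\|_{C^2}\le C\|f\|_{L^2}^{1/16}\|f\|_{H^4}^{15/16}$, we conclude that
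\[
\|(\uv,me^\ell,\Psi)\|_{C^2}+\alpha\|\Psi\|_{C^0}\le C_R .
\]
The map $z\mapsto z(1+z^2/\alpha^2)^{\alpha/2}$ has derivative at least $1$. Its inverse has the form $z\mapsto z\Phi_\alpha(z)$, where $0<\Phi_\alpha\le1$ and $\Phi_\alpha$ is smooth on compact sets, uniformly in $\alpha$. Hence
\[
\alpha^2\sigma/\varpi=\Psi\,\Phi_\alpha\big(\varpi\Psi/(\alpha q)\big)
\]
obeys the same bounds as $\Psi$. We recover $\ell$, $w$, $m$ and $\widehat b$ algebraically from these quantities, with bounds $C_R$.

\emph{Step 3. Continuation.} Choose $M=2C_R$, and then choose $\tau_*$. Let $(\tau_1,\tau_0]$ be the maximal interval on which the solution exists and satisfies \eqref{Boot}. By Step 2, \eqref{Boot} holds there with $M/2$. By Proposition \ref{prop:tot}(a), every $\cE_K$ is bounded. If $\tau_1>0$, the solution extends smoothly to $\tau_1$, and Step 1 continues it further. Hence $\tau_1=0$. The bound $\cE_N\le C_M$ gives \eqref{main.est}.
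\end{proof}

\begin{remark}\label{rem:multi}
For several fluids, each has its own $\alpha,\kappa,\omega,\Omega,\cT,\cD$, and $\cX$ contains the undifferentiated variables of all of them. The fluids are coupled only through $S$, for which we used only pointwise bounds and $\|S\|_{H^K}\lesssim\cX$. Summing the inequalities over the fluids gives the same conclusions, with constants that depend also on their number.
\end{remark}

\section{The asymptotic behavior at infinity and the limit \texorpdfstring{$c_s\to1$}{cs to 1}}\label{sec:asym}

In the next two propositions, $O(\cdot)$ refers to every $C^K(\Sigma)$ norm, with constants that depend on the solution.

\begin{proposition}\label{prop:asym}
Let $c_s^2>\frac13$. The solution of Proposition \ref{prop:global} satisfies \eqref{asym}, and the limits have the properties stated in Theorem \ref{thm}(iii).
\end{proposition}

\begin{proof}
All variables in \eqref{Boot} are $O(1)$. By \eqref{theta2}, $\theta=O(\omega)$, which is integrable in $\tau$. The equation $L(\tau^{-A_s}\sigma)=-\alpha\theta\,\tau^{-A_s}\sigma$ then gives $\sigma=O(\tau^{A_s})$. Returning to \eqref{theta2}, we find $\theta=O(1+\tau^{2A_s-1})$. Hence
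\[
\partial_0g,\ \partial_0\uv=O(1),\qquad\partial_0m,\ \partial_0(\tau^{-A_s}\sigma)=O(1+\tau^{2A_s-1}).
\]
Integrate from $\tau=0$, use $g^{0\mu}=-\delta^\mu_0+O(\tau)$, and recover $v_0$ from $g^{-1}(v,v)=-\sigma^2$. This gives \eqref{asym}, and shows that $v^\infty$ is null. It is nonzero by \eqref{main.est}.

Since $L^i=O(1)$, the flow of $L$ converges to a diffeomorphism of $\Sigma$ as $\tau\to0$. Along the flow, $m$ is multiplied by $\exp(-\int\theta)$, which has a finite positive limit.
\end{proof}

\begin{proposition}\label{prop:gauss}
Near infinity there are coordinates in which $\bg=-dt^2+g_t$, with
\[
g_t=e^{2t}g^\infty+O(1),\qquad\mathsf k:=\tfrac12g_t^{-1}\partial_tg_t-\mathrm{Id}=O(e^{-2t}).
\]
The spacetime is future causally geodesically complete. Both statements include $c_s^2=\frac13$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the algebra of functions near $\tau=0$ that stay bounded under repeated differentiation by $Y_i$ and $\tau\partial_0$. The equations express $\tau\partial_0$ of $g^{-1},\partial g^{-1},y,w,\ell,m,b$ as smooth functions of $\tau$, of these variables, and of their spatial derivatives. By induction, all of these variables belong to $\mathcal A$.

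The function $t=-\log\tau-f$ satisfies $\bg^{-1}(dt,dt)=-1$ exactly when
\[
y^0-2g^{0\mu}Y_\mu f+\tau g^{-1}(df,df)=0 .
\]
For small $\tau$ and bounded $Yf$, this can be solved for $\partial_0f$. The result is a Hamilton--Jacobi equation whose Hamiltonian is bounded, along with all its derivatives in the spatial and momentum variables. The method of characteristics, with $f=0$ at $\tau=0$, gives a solution near $\tau=0$ with $f,\partial_0f\in\mathcal A$.

Put $\hat\tau=e^{-t}=\tau e^f$. The components of $\hat\tau^2\bg=e^{2f}g$ and of $d\hat\tau=e^f(d\tau+\tau df)$ lie in $\mathcal A$, together with their first derivatives. Flowing from $\tau=0$ along the gradient of $\hat\tau$ for $e^{2f}g$, we obtain
\[
\bg=\hat\tau^{-2}(-d\hat\tau^2+\gamma_{\hat\tau}),\qquad\gamma_0=g^\infty .
\]
Derivatives tangent to the level sets of $\hat\tau$ are combinations of $Y_i$ and $\tau\partial_0$. Hence $\gamma_{\hat\tau}$ and $\partial_{\hat\tau}\gamma_{\hat\tau}$ are $O(1)$, and so $\mathsf k=O(e^{-t})$.

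With one index raised by $g_t$, both $\mathrm{Ric}(g_t)$ and the spatial part of $S$ are $O(e^{-2t})$. The spatial Einstein equations therefore give
\[
\partial_t\mathsf k+3\mathsf k+(\tr\mathsf k)\mathrm{Id}=O(e^{-2t}).
\]
Integrating the trace and the trace-free part separately gives $\mathsf k=O(e^{-2t})$. The expansion of $g_t$ follows.

Along a future inextendible causal geodesic, $t\to\infty$. For large $t$ we have $\partial_tg_t\ge0$, so the geodesic equation makes $t$ a concave function of the affine parameter. The affine parameter is therefore unbounded.
\end{proof}

\begin{proposition}\label{prop:limit}
Theorem \ref{thm}(iv) holds.
\end{proposition}

\begin{proof}
Along the sequence, \eqref{Boot} and \eqref{main.est} hold uniformly, and eventually $\delta_s=\frac12$. By \eqref{transport} and \eqref{b2},
\[
|\partial_0(g,w,\ell,m)|\lesssim\omega\lesssim(\tau\tau_0)^{-1/2}.
\]
Also $|\partial_0(\partial g^{-1},y)|\lesssim\tau^{-1}$. By interpolation and the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $(g,w,\ell,m)$ converges in $C([0,\tau_0];H^{N-1/4})$. The variables $(\partial g^{-1},y)$ converge in the same spatial norm, locally uniformly in $\tau>0$. This norm controls $C^2$.

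We have $|b|\lesssim\alpha^{-3}$, so $b$ and $s=\lambda b$ tend to zero locally uniformly. We can therefore pass to the limit in \eqref{redG}, \eqref{BP}, \eqref{theta.id} and $Lm=-\theta m$. The limit solves the reduced system with $\sigma=0$ and $S=2\tau^2m\,v\otimes v$, and the limiting data satisfy the constraints.

After multiplying $m$ by $\frac32$, this is the system with $\kappa=0$ and $c_s^2=\frac13$. We take $\tau_*$ small enough that Proposition \ref{prop:global} applies with $2R$ in place of $R$. It provides a smooth solution with the limiting data. For the limit solution, the equations show that $g$ is $C^2$ and that $w,\ell,m,B_{IJ}$ are $C^1$ in spacetime. This is all the regularity used in Proposition \ref{prop:diff} with $K=0$, so the two solutions coincide. Hence the whole sequence converges.
\end{proof}

\appendix

\section{Initial data with freely prescribed matter fields}\label{app}

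\begin{proposition}
For every $N\ge4$ and $R_0\ge1$ there is an $R$ such that the following holds for all sufficiently small $\tau_0$, uniformly in $c_s$ and $\kappa$. Let $\mathring\uv$, $\mathring m\ge0$ and $\mathring\sigma=\kappa\tau_0^{A_s}\mathring m^\alpha$ be smooth, with
\[
\|\mathring\uv\|_{H^{N+1}}+\|\mathring m\|_{H^N}+\alpha^3\|\mathring\sigma\|_{H^{N+1}}\le R_0,\qquad|\mathring\uv|_{\bar g}\ge R_0^{-1}.
\]
Then there are smooth $\mathring g,\mathring k$ such that \eqref{constraints}, \eqref{data1} and \eqref{data2} hold.
\end{proposition}

\begin{proof}
We use the conformal method. By \cite{Loh}, $\Sigma$ carries a metric of negative Ricci curvature. By Bochner's argument it has no nonzero conformal Killing field, and its conformal class contains a metric $\gamma_*$ of scalar curvature $-6$. Let $\mathbb L$ be the conformal Killing operator of $\gamma_*$. Then $\dv_{\gamma_*}\mathbb L:H^{N+2}\to H^N$ is invertible. We look for
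\[
\gamma=\varphi^4\gamma_*,\qquad\mathring g=\tau_0^{-2}\gamma,\qquad\mathring k=-(1+\tau_0^2)^{1/2}\mathring g+\tau_0\varphi^{-2}\mathbb L\xi .
\]
The constraints \eqref{constraints} become
\begin{align*}
\dv_{\gamma_*}\mathbb L\xi&=(1+c_s^2)\varphi^6\mathring m\,(|\mathring\uv|_\gamma^2+\mathring\sigma^2)^{1/2}\,\mathring\uv,\\
\mathrm{Scal}(\gamma)+6&=\tau_0^4\varphi^{-12}|\mathbb L\xi|^2_{\gamma_*}+2\tau_0^2\mathring m\big((1+c_s^2)|\mathring\uv|_\gamma^2+\mathring\sigma^2\big).
\end{align*}
The first equation determines $\xi\in H^{N+2}$ as a bounded Lipschitz function of $\varphi$ near $1$ in $H^{N+2}$. The right side of the second is then $O(\tau_0^2)$ in $H^N$, with Lipschitz constant $O(\tau_0^2)$. Its left side vanishes at $\varphi=1$, where it has the invertible linearization $-8\Delta_{\gamma_*}+24$. The contraction mapping principle gives a solution with $\|\varphi-1\|_{H^{N+2}}=O(\tau_0^2)$, which is smooth by elliptic regularity. Finally, $\|\tau_0(\mathring k+\mathring g)\|_{H^N}=O(\tau_0)$.
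\end{proof}

\end{document}
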